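# Stable double-exponential growth at the maximal rate for the 2D Euler equation, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zlatoš constructed odd solutions of the Euler equation on the half-plane whose vorticity gradients grow at the maximal double-exponential rate. We remove the symmetry. The maximal rate is $\operatorname{osc}\omega_0/\pi$, and it is attained exactly on a nonempty open subset of the nonnegative compactly supported data. We also obtain double-exponential growth on smooth domains with no axis of symmetry.

## 1. Introduction

With the sign convention of [Z], the Euler equation on a domain $D$ is
$$\omega_t+u\cdot\nabla\omega=0,\qquad u=(-\partial_2\psi,\partial_1\psi),\qquad \psi=(-\Delta_D)^{-1}\omega ,$$
where $\Delta_D$ is the Dirichlet Laplacian. We use the classical theory freely: Yudovich existence and uniqueness, conservation of energy, and propagation of Lipschitz regularity. Let $H=\mathbb R\times(0,\infty)$, call $\partial H$ the *wall*, and put $B_r=\{x\in\overline H:|x|<r\}$ and $\operatorname{osc}f=\sup f-\inf f$.

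### Known results

Kiselev and Šverák [KS] proved that $\|\nabla\omega(t)\|_\infty$ can grow double-exponentially on a disc, and asked about arbitrary smooth domains. Xu [X] treated bounded domains with an axis of symmetry. Zlatoš [Z] proved on $H$ that
$$\limsup_{t\to\infty}t^{-1}\ln\ln\|\nabla\omega(t)\|_\infty\le 2\|\omega_0\|_\infty/\pi,$$
constructed solutions attaining this rate, and extended the construction to domains with an axis of symmetry. Cao, Fan and Qin [CFQ] obtained double-exponential growth on the hemisphere. In all these examples the vorticity is odd across an axis that meets the boundary. Oddness fixes the hyperbolic point and gives the strain a sign at every scale. Arbitrarily small perturbations destroy it.

On $\mathbb R^2$, Chen and Zhang [CZ] recently obtained growth $\exp(ce^{t/\pi})$ for a solution with non-integrable vorticity and unbounded velocity. Their lower bounds for finite energy are of the form $e^{o(t)}$.

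For open sets of data without symmetry, the best rate I know is the superlinear growth of Jeong, Yao and Zhou [JYZ]. See [AS] for generic small-scale creation.

### New results

Let $\mathcal P_R$ be the set of nonnegative Lipschitz functions on $\overline H$ supported in $\overline{B_R}$, with the $W^{1,\infty}$ metric.

**Theorem 1.** *For every $R>0$ there is a nonempty open subset of $\mathcal P_R$, containing $C^\infty$ functions, such that every $\omega_0$ in it generates a solution on $H$ with*
$$\lim_{t\to\infty}\frac{\ln\ln\|\nabla\omega(t)\|_\infty}{t}=\frac{\operatorname{osc}\omega_0}{\pi}.$$

The data lie near a *Sadovskii patch*, by which we mean a set $A\subset H$ whose indicator maximizes the kinetic energy among all $0\le f\le1$ with $\int x_2f=1$. Such a patch is a bounded travelling wave that rests on a segment of the wall (Section 5). Let $A^+$ be the union of $A$ with the interior of that segment.

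A *step domain* is $D_L=\{x_2>g(x_1-L)\}$, where $g$ is smooth and nondecreasing, $g=0$ on $(-\infty,0]$, and $g'$ has compact support. If $g\equiv0$, it is $H$. Otherwise it has no axis of symmetry.

**Theorem 2.** *Fix $g$, a Sadovskii patch $A$, a radius $R_*$ with $\overline A\subset B_{R_*}$, and $\mu\in(0,1]$. There are $\varepsilon,T,L_0>0$ and a compact set $Q\subset A^+$ with the following property. If $L\ge L_0$, $\omega_0\in\mathcal P_{R_*}$, and*
$$\omega_0\le1,\qquad \|\omega_0-1_A\|_{L^1}<\varepsilon,\qquad \omega_0\ge\mu\ \text{ on }Q,$$
*then the solution on $D_L$ satisfies $\|\nabla\omega(t)\|_\infty\ge\exp\big(e^{\mu(t-T)/\pi}\big)$ for all $t\ge T$.*

The next theorem shows that the rate in Theorem 1 is maximal. It also sharpens both half-plane bounds of [Z].

**Theorem 3.** *(a) Let $0\ne\omega_0\in(W^{1,\infty}\cap L^1)(H)$ and $\gamma=\operatorname{osc}\omega_0/\pi$. Then*
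$$\|\nabla\omega(t)\|_\infty\le\big(C(e+\|\nabla\omega_0\|_\infty)\big)^{e^{\gamma t}}\qquad(t\ge0),$$
*where $C$ depends only on $\|\omega_0\|_1$ and $\|\omega_0\|_\infty$. Moreover, $\lim_{t\to\infty}e^{-\gamma t}\ln(e+\|\nabla\omega(t)\|_\infty)$ exists and is finite.*

*(b) There is an absolute constant $c>0$ such that, if also $\omega_0$ is odd in $x_1$ and $1_{(\varepsilon,1)\times(0,1)}\le\omega_0\le1$ on $(0,\infty)^2$ with $\varepsilon<c$, then*
$$\|\nabla\omega(t)\|_\infty\ge(c/\varepsilon)^{e^{2t/\pi}}\qquad(t\ge0).$$

Thus $\ln\|\nabla\omega(t)\|_\infty$ is asymptotic to a positive multiple of $e^{\gamma t}$ for the data in (b), and for those in Theorem 2 with $g\equiv0$ and $\mu=1$.

The sign condition is essential to our proofs of Theorems 1 and 2. Sign-changing perturbations, bounded domains without symmetry, and the finite-energy problem on $\mathbb R^2$ are not settled here.

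### Method

We follow a wall particle just ahead of the vortex. Section 3 shows that nonnegative strain at this particle, at all small scales, forces maximal growth. This refines the barrier method of [KS, Z]. Orbital stability controls the strain at one fixed scale, an idea used in [D, CJ, JYZ].

The main new step is to pass from that scale to all smaller ones. Without symmetry, vorticity can lean over the particle and contribute negative strain on arbitrarily many scales. In Section 4 we control the sum of these contributions by a Lyapunov functional.

## 2. The velocity near a wall particle

Write $y^*=(-y_1,y_2)$ and $\mathcal K(x)=(x_2,-x_1)/(2\pi|x|^2)$. For $f$ on $H$, let $\tilde f$ be its odd extension, $\psi[f]=(-\Delta_H)^{-1}f$, and $u[f]=\mathcal K*\tilde f$. Recall that
$$\sup_y\int\frac{|F(z)|}{|y-z|}\,dz\le C\|F\|_1^{1/2}\|F\|_\infty^{1/2}.\tag{2.1}$$

A *wall frame* is a pair $(w,V)$ with $w\in C([0,\infty);L^1(H))$ and $|w|\le1$ that has the following properties on $\overline{B_1}$.

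* Both $w$ and $V$ are continuous, and Lipschitz in $y$ locally uniformly in $t$.
* $V$ is divergence-free and tangent to the wall, and $w_t+V\cdot\nabla w=0$.
* $V(y)=u[w](y)-u[w](0)+s(t)y^*+\zeta(t,y)$, where $s$ is continuous, $\zeta(t,0)=0$ and $|\nabla\zeta|\le|y|$.

If $\omega$ is a Lipschitz solution on $H$ with $|\omega|\le1$, and $X(t)e_1$ is a particle trajectory on the wall, then
$$w(t,y)=\omega(t,Xe_1+y),\qquad V(t,y)=u(t,Xe_1+y)-u(t,Xe_1)\tag{2.2}$$
is a wall frame with $s=\zeta=0$. The extra terms are needed only for step domains.

Suppressing $t$, define the strain and the remainder by
$$S(r)=s+\frac2\pi\int_{H\setminus B_r}\frac{z_1z_2}{|z|^4}w(z)\,dz,\qquad v(y)=V(y)-S(|y|)y^*.$$
In polar coordinates,
$$-r\partial_rS=\frac2\pi\int_0^\pi\cos\alpha\sin\alpha\;w(r,\alpha)\,d\alpha,\qquad\text{so }|r\partial_rS|\le1.\tag{2.3}$$

For $j\in\mathbb Z$, let $r_j=2^{-j}$, $\mathcal R_j=\{z\in\mathbb R^2:r_j\le|z|<2r_j\}$ and $m_j=r_j^{-2}\int_{\mathcal R_j}|\tilde w|$. Let $F_j$ be the restriction of $\tilde w$ to $\mathcal R_{j-1}\cup\mathcal R_j\cup\mathcal R_{j+1}$.

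**Lemma 2.1.** *For $y\in\mathcal R_j\cap\overline{B_1}$,*
$$|v(y)|\le|\mathcal K*F_j(y)|+Cr_j\Big(r_j+\sum_i2^{-|i-j|}m_i\Big).$$
*In particular, there is an absolute constant $C_0\ge1$ with*
$$|V(y)-S(|y|)y^*|\le C_0|y|.\tag{2.4}$$

*Proof.* The off-diagonal entries of $\nabla\mathcal K$ are even in $z_2$, and its diagonal entries are $\mp z_1z_2/(\pi|z|^4)$. Hence
$$v(y)-\zeta(y)=\int\big[\mathcal K(y-z)-\mathcal K(-z)-1_{|z|>|y|}\nabla\mathcal K(-z)y\big]\tilde w(z)\,dz.$$
On $\mathcal R_i$, the bracket is $O(|y|^2/|z|^3)$ if $i\le j-2$, and $O(1/|z|)$ if $i\ge j+2$. If $|i-j|\le1$, its last two terms are $O(1/r_j)$. This gives the first bound, and (2.1) then gives (2.4). ∎

When $s=\zeta=0$, (2.4) holds for all $y$ by scaling. Applying it with base point $(y_1,0)$ gives, for $|f|\le1$,
$$|u_1[f](y)-u_1[f](y_1,0)|\le C_0y_2.\tag{2.5}$$

**Proof of Theorem 3(a).** Let $G=\|\nabla\omega(t)\|_\infty$. Fix $x\in H$ and a unit vector $n$. Then $n\cdot\nabla u(x)n$ is the principal value integral of $\tilde\omega$ against $(2\pi\rho^2)^{-1}\sin(2\alpha+\alpha_0)$, in polar coordinates centred at $x$.

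On a circle of radius $\rho<x_2$ we may subtract any constant from $\omega$. Such circles therefore contribute at most $\min(\gamma,CG\rho)\,d\rho/\rho$. The region $x_2<\rho<2x_2$ contributes $O(1)$.

In the region $\rho>2x_2$, moving the centre to $(x_1,0)$ costs $O(1)$. The resulting integral is bounded by $|S(2x_2)|$, computed at that wall point. Subtracting a constant in (2.3) shows that its density is again at most $\min(\gamma,CG\rho)\,d\rho/\rho$.

Radii larger than $1$ contribute at most $C\|\omega\|_1$. Therefore
$$|n\cdot\nabla u(x)n|\le\gamma\ln(e+G)+C.\tag{2.6}$$
This bounds the logarithmic rate at which the distance between two trajectories changes. So $\ell=\ln(e+G)$ satisfies $\ell(t)\le\ell(t')+\int_{t'}^t(\gamma\ell+C)$ for $t'<t$. By Gronwall's inequality, $e^{-\gamma t}(\ell+C/\gamma)$ is nonincreasing. Since $\gamma\ge\|\omega_0\|_\infty/\pi$, both claims follow. ∎

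## 3. Nonnegative strain forces maximal growth

Put $Z_\pm(\delta,R)=\{y\in\overline{B_R}:\pm y_1\ge\delta\}$.

**Proposition 3.1.** *There is a decreasing function $M(\gamma)>0$ with the following property. Let $-1\le a<b\le1$, $\gamma=(b-a)/\pi$, $R_0\le1$ and $\ln(R_0/\delta_0)>M(\gamma)$. Suppose that a wall frame satisfies $S(t,r)\ge0$ for all $t\ge0$ and $r\le R_0$, and that*
$$w(0)\ge b\ \text{ on }Z_+(\delta_0,R_0),\qquad w(0)\le a\ \text{ on }Z_-(\delta_0,R_0).$$
*Then for all $t\ge0$,*
$$\|\nabla w(t)\|_{L^\infty(B_1)}\ge\frac{b-a}{2R_0}\exp\Big[\Big(\ln\frac{R_0}{\delta_0}-M(\gamma)\Big)e^{\gamma t}\Big].$$

*Proof.* Set
$$C_1=2C_0+2,\quad J=\frac{2C_1+1}\gamma,\quad C_2=C_0+\frac{36J^2}\gamma,\quad M=\frac{4J+C_1+C_2}\gamma.$$
Starting from $\delta_0$ and $R_0$, solve
$$\delta'=-(S(\delta)-C_1)\delta,\qquad R'=-(S(R)+C_2)R$$
for as long as $\delta<R$. Note that $R$ decreases. For $0<|y|\le R$ put $h=\ln(R/|y|)$ and $\kappa=J/(J+h)$, and define
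$$G_\pm(t)=\{y\in B_R:\ \pm y_1>\delta+\kappa y_2\}.$$
We claim that
$$w\ge b\ \text{ on }G_+(t),\qquad w\le a\ \text{ on }G_-(t).\tag{3.1}$$
This holds at $t=0$.

*Step 1: (3.1) implies*
$$S(r)-S(r')\ge\gamma\ln(r'/r)-4J\qquad(\delta\le r\le r'\le R).\tag{3.2}$$
On the half-circle of radius $r$, points outside $G_+\cup G_-$ have $|\cos\alpha|\le\delta/r+\kappa$. So (2.3) gives $-r\partial_rS\ge\gamma-\frac4\pi(\delta/r+\kappa)^2$. Since $\int_\delta^R(\delta/r+\kappa)^2\,dr/r\le1+2J$, we get (3.2). It follows that
$$\big(\ln(R/\delta)\big)'\ge\gamma\big(\ln(R/\delta)-M\big).\tag{3.3}$$

*Step 2: while $S(r)\ge\gamma\ln(R/r)-5J$ on $[\delta,R]$, no trajectory enters $G_\pm$.* Along a trajectory in $\overline{B_R}$, (2.3), (2.4) and $S\ge0$ give
$$h'\le S(|y|)-S(R)+C_0-C_2\le h-36J^2/\gamma.$$
So no trajectory enters through $|y|=R$, and
$$\kappa'=-\kappa^2h'/J\ge36J\kappa^2/\gamma-1.$$
For $|y|\ge\delta$, the identity $\kappa h=J(1-\kappa)$ and $\gamma\le1$ now give
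$$2\kappa S(|y|)+\kappa'\ge2\gamma J-12J\kappa+36J\kappa^2/\gamma-1\ge\gamma J-1=2C_1.$$
On the curve $y_1=\delta+\kappa y_2$ we have $\delta\le|y|\le\delta+2y_2$, and $(S(\delta)-S(|y|))\delta\le|y|$ by (2.3). Hence, on this curve,
$$(y_1-\delta-\kappa y_2)'\le(2C_0+1)|y|-C_1\delta-(2\kappa S(|y|)+\kappa')y_2\le-\delta<0.$$
The same computation applies to $G_-$.

Step 2 propagates (3.1). Step 1 then gives the hypothesis of Step 2 with $4J$ in place of $5J$, and shows that $R/\delta$ increases. By continuity, (3.1)–(3.3) hold for all time. Finally, $w(t,\delta e_1)-w(t,-\delta e_1)\ge b-a$, and integrating (3.3) gives the stated bound. ∎

**Proof of Theorem 3(b).** Oddness and nonnegativity in the first quadrant are preserved, so the frame with $X=0$ has $S\ge0$. Apply Proposition 3.1 with $b=-a=1$, $R_0=1$ and $\delta_0=\varepsilon$. ∎

A plateau on which $w$ equals its maximum does not survive perturbation of the data. The next result shows that the flow creates one asymptotically.

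**Proposition 3.2.** *There are absolute constants $\eta\in(0,\frac12)$ and $N>M(1/2\pi)$ with the following property. Assume the hypotheses of Proposition 3.1, with $0\le w\le1$, $a=0$ and $b=1-\eta$. Suppose that for some $r_*\in[e^N\delta_0,e^{-N}R_0]$,*
$$1-w(0,y)\le|y-r_*e_1|/r_*\quad\text{on }Z_+(\delta_0,R_0).$$
*Then $\liminf_{t\to\infty}t^{-1}\ln\ln\|\nabla w(t)\|_{L^\infty(B_1)}\ge1/\pi$.*

*Proof.* Keep the notation of the previous proof, and let $M_0=M(1/2\pi)$. Let $r(t)e_1$ be the trajectory starting at $r_*e_1$. By (2.4) and (3.2), both $\ln(R/r)$ and $\ln(r/\delta)$ increase while they exceed $M_0$. Hence, for all $t$,
$$e^N\delta\le r\le e^{-N}R,\qquad S(r)\ge\gamma N-4J.\tag{3.4}$$

For $y_1>0$ define
$$\varphi(t,y)=|\ln(y_1/r)|+y_2/y_1,\qquad\Omega_t=\{\varphi<m\},\qquad m=M_0+2+e^{M_0+1}.$$
On $\Omega_t$, $\varphi$ is comparable to $|y-re_1|/r$, with absolute constants. For large $N$ we have $\Omega_0\subset Z_+(\delta_0,R_0)$. So initially $1-w\le C_3\varphi$ for an absolute $C_3\ge1$. This inequality is automatic wherever $\varphi\ge1$.

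*Claim: if $1-w\le2C_3\varphi$ at time $t$, then $\varphi'\ge\varphi/4$ along trajectories in $\Omega_t$.*

Rescale space so that $r=1$ at this time, and fix a large $\Lambda$. On the box $(-\Lambda,\Lambda)\times(0,\Lambda)$ write $w=1_{y_1>0}-f$, and set $f=0$ elsewhere. By (3.1) and (3.4), $\|f\|_1\to0$ as $\eta\to0$ and $N\to\infty$, uniformly in $t$. By hypothesis, $|\tilde f(z)|\le C|z-e_1|$. Since
$$|\mathcal K(y-z)-\mathcal K(e_1-z)|=\frac{|y-e_1|}{2\pi|y-z||e_1-z|},$$
two applications of (2.1) give
$$|u[f](y)-u[f](e_1)|\le C\|f\|_1^{1/4}|y-e_1|.$$

On $\Omega_t$, the vorticity outside the box contributes to $V$ a multiple of $y^*$ and an error that is $O(1/\Lambda)$ in $C^1$. The rescaled $\zeta$ is $O(e^{-N})$ in $C^1$.

The remaining field $V^0=u[1_{(0,\Lambda)^2}]-u[1_{(0,\Lambda)^2}](0)$ is smooth on $\overline{\Omega_t}$. On the wall, $V_2^0=0$ and
$$\partial_1V^0_1(y_1,0)=-\frac1{2\pi}\ln\frac{1+\Lambda^2/y_1^2}{1+\Lambda^2/(\Lambda-y_1)^2}=\frac{\ln y_1}\pi+c_\Lambda+O(1/\Lambda).$$

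Given $\epsilon>0$, choose first $\Lambda$ and then $\eta$ and $N$. Adding the contributions, we obtain on $\Omega_t$
$$\Big|\Big(\ln\frac{y_1}r\Big)'-\frac1\pi\ln\frac{y_1}r\Big|\le C_\Lambda\frac{y_2}{y_1}+\epsilon\varphi,\qquad\Big(\frac{y_2}{y_1}\Big)'\ge\big(2S(r)-C_\Lambda\big)\frac{y_2}{y_1}-\epsilon\varphi.$$
Take $2\epsilon<1/\pi-1/4$. For large $N$, (3.4) gives $S(r)\ge C_\Lambda+1$, and the claim follows.

While the hypothesis of the claim holds, backward trajectories from $\Omega_t$ remain in $\{\varphi<m\}$, and so
$$1-w(t,y)\le C_3e^{-t/4}\varphi(t,y)\quad\text{on }\Omega_t.\tag{3.5}$$
Since $V$ is Lipschitz, the bound $1-w\le C_3\varphi$ at one time implies $1-w\le2C_3\varphi$ for a short time afterwards. Thus (3.5) holds for all $t$.

At a late time $t_1$, put $R_1=r(t_1)$ and $\delta_1=e^{-M_0-1}R_1$. Then $Z_+(\delta_1,R_1)\subset\Omega_{t_1}$. Also $Z_-(\delta_1,R_1)\subset G_-(t_1)$ by (3.4), if $N$ is large. Restart Proposition 3.1 at $t_1$ with $a=0$ and $b=1-C_3me^{-t_1/4}$. The lower limit is then at least $b/\pi$. Let $t_1\to\infty$. ∎

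## 4. The strain stays positive at all small scales

All constants in this section are absolute. We first need a bound, with no logarithmic loss, for the interaction of vorticity concentrated near a line.

**Lemma 4.1.** *Let $|F|\le1$ and $0\le f\le1$ have compact support in $\mathbb R^2$. Put $p=\int|z_1||F|$ and $n=\int|y_1|f$. Then*
$$\int f\,|\mathcal K*F|\le C(\sqrt{np}+n).$$

*Proof.* Let $U=\mathcal K*F$. The weight $|y_1|$ is in the Muckenhoupt class $A_3$. Hardy's inequality on horizontal lines and the weighted Calderón–Zygmund inequality [St, Ch. V] give
$$\int\frac{|U(y)-U(0,y_2)|^3}{y_1^2}\,dy\le27\int|y_1||\partial_1U|^3\le C\int|y_1||F|^3\le Cp.$$
By Hölder's inequality,
$$\int f\,|U(y)-U(0,y_2)|\le Cn^{2/3}p^{1/3}\le C(\sqrt{np}+n).$$

Next let $T_F(z_2)=\int|F|\,dz_1$. Since $|F|\le1$, we have $T_F^2\le4\int|z_1||F|\,dz_1$. Hence $\|T_F\|_2^2\le4p$, and likewise $\|T_f\|_2^2\le4n$.

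Up to constant factors, the components of $\mathcal K(z_1,\cdot)$ are the conjugate Poisson and Poisson kernels. So for $\phi\in C_c^\infty(\mathbb R)$,
$$\Big|\int U(0,y_2)\phi(y_2)\,dy_2\Big|\le C\int T_F\,(\mathsf M\phi+\mathsf M\mathsf H\phi)\le C\sqrt p\,\|\phi\|_2,$$
where $\mathsf M$ is the maximal operator and $\mathsf H$ is the Hilbert transform. Thus $\|U(0,\cdot)\|_2\le C\sqrt p$, and $\int f\,|U(0,y_2)|\,dy\le C\sqrt{np}$. ∎

The negative part of the strain kernel is $k_-(z)=\max(-z_1,0)\,z_2/|z|^4$.

**Proposition 4.2.** *There is an absolute constant $K\ge8C_0$ with the following property. Let $(w,V)$ be a wall frame with $w\ge0$, and let $r_\circ\le1$. Suppose that $w(0)$ vanishes near the origin and $\int_{B_{r_\circ}}k_-w(0)\le1$. Suppose also that for $0\le t\le t_1$,*
$$S(t,r_\circ)\ge K,\qquad w(t)=0\ \text{ on }\{y\in B_{r_\circ}:y_2+2y_1<0\}.$$
*Then $S(t,r)\ge K/2$ for all $t\le t_1$ and $r\le r_\circ$.*

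*Proof.* Rescale so that $r_\circ=1$.

*Step 1: the remainder on one annulus.* Define
$$p_j=r_j^{-4}\int_{\mathcal R_j\cap H}|z_1|z_2\,w\quad(j\ge2),\qquad p_j=1\quad(j\le1),\qquad q_j=\sum_i2^{-|i-j|}p_i.$$
Let $j\ge1$, let $0\le f\le1$ be supported in $\mathcal R_j\cap H$, and put $n=r_j^{-4}\int|y_1|y_2f$. We claim that
$$r_j^{-3}\int f|v|\le C(\sqrt{nq_j}+n).\tag{4.1}$$

The set $\{y\in\mathcal R_j:|y_1y_2|\le\tau r_j^2\}$ has area at most $C\tau r_j^2$. Optimizing in $\tau$ gives $r_j^{-2}\int f\le C\sqrt n$, and likewise $m_i\le C\sqrt{p_i}$. Also $r_j\le\sqrt{q_j}$. By Cauchy–Schwarz, this handles every term in Lemma 2.1 except $\mathcal K*F_j$.

For that term, split $f$ along $|y_1|=|y_2|$. The two parts are treated in the same way with the coordinates exchanged, so assume $|y_1|\le|y_2|$ on the support of $f$. The part of $F_j$ in $\{|z_1|>2|z_2|\}$ is at distance at least $cr_j$ from this support, so the mass bounds above suffice for it. On the rest of the support of $F_j$, and on that of $f$, the second coordinate has size comparable to $r_j$. Lemma 4.1 now gives (4.1).

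*Step 2: the functional.* Let $\chi$ be a smooth, radial, nonincreasing cutoff, equal to $1$ on $B_{1/2}$ and supported in $B_1$. Put
$$k_r(z)=\frac{|z_1|z_2}{(|z|^2+r^2)^2},\qquad P(r)=K+\frac2\pi\int\chi k_rw,\qquad P_j=K+\sum_{i=1}^jp_i.$$
Then $P$ is nonincreasing in $r$ and $|r\partial_rP|\le4P$. For $j\ge1$ and $r_j\le r<2r_j$, $P(r)$ is comparable to $P_j$. For an absolute $\beta\in(0,\frac12]$ chosen below, define
$$Y(t)=\int\chi(z)\,k_-(z)\,P(t,|z|)^{-\beta}\,w(t,z)\,dz.$$
Since $V$ is Lipschitz and vanishes at $0$, $w$ vanishes near $0$ on bounded time intervals. So $Y$ is locally Lipschitz, and $Y(0)\le1$.

Assume for now that $Y\le2$. From the definitions,
$$S(r)=S(1)-K+P(r)-\frac4\pi\int_{|z|>r}\chi k_-w+O(1).$$
By monotonicity of $P$, the integral is at most $YP(r)^\beta\le2\sqrt{P(r)}$. For large $K$, therefore, $S(r)-(S(1)-K)$ lies between $\frac34P(r)$ and $\frac54P(r)$. Since $S(1)\ge K$,
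$$S(r)\ge P(r)/2\ge K/2,\qquad S(r')\le2S(r)\quad(r\le r'\le1).\tag{4.2}$$
It remains to show that $Y$ cannot exceed $1$.

*Step 3: the weight changes at a controlled rate.* We have $\partial_tP(r)=\frac2\pi\int wV\cdot\nabla(\chi k_r)$. The term containing $\nabla\chi$ is $O(S(r))$ by (4.2).

Next, $|z^*\cdot\nabla k_r|\le4k_r$, and $0\le S(|z|)\le2S(r)+\ln_+(r/|z|)$ by (4.2) and (2.3). So the field $S(|z|)z^*$ contributes $O(S(r)P(r))$.

Finally, $|\nabla k_r|\le C|z|(|z|^2+r^2)^{-2}$. Let $r_j\le r<2r_j$. Using (2.4) on $B_{r_j}$, and (4.1) with $f=w1_{\mathcal R_i}$ for $1\le i\le j$, we see that $v$ contributes at most $C+C\sum_{i=1}^jq_i\le CP_j$.

Since also $|V(z)|\le CS(|z|)|z|$, there is $C_4\ge2$, independent of $K$ and $\beta$, such that
$$\big|(\partial_t+V\cdot\nabla)P(t,|z|)\big|\le C_4\,S(|z|)\,P(|z|).$$
Fix $\beta=1/C_4$.

*Step 4: damping.* At points of $B_1$ where $z_1<0$ and $w\neq0$, we have $|z_1|\le z_2/2$. At such points $z^*\cdot z\ge\frac35|z|^2$, and
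$$z^*\cdot\nabla k_-=-4k_-\,\frac{z^*\cdot z}{|z|^2}\le-2k_-.$$
There we also have $V\cdot z>0$, so $V\cdot\nabla\chi\le0$. By Step 3,
$$Y'\le\int_{z_1<0}\chi wP^{-\beta}\big(-Sk_-+C|v||z|^{-3}\big)\,dz.$$

Apply (4.1) to $f=\chi w1_{\mathcal R_j\cap\{z_1<0\}}$, and call the corresponding weighted mass $n_j$. Then $Y$ is comparable to $\sum_{j\ge1}P_j^{-\beta}n_j$. For large $K$, (4.2) and Young's inequality give
$$Y'\le\sum_{j\ge1}P_j^{-\beta}\big(-cP_jn_j+C\sqrt{n_jq_j}+Cn_j\big)\le-c'KY+C\sum_{j\ge1}q_jP_j^{-1-\beta}.$$
Since $p_i\le C$, we have $P_i\le C(1+|i-j|)P_j$ for $i,j\ge1$. Hence
$$\sum_{j\ge1}q_jP_j^{-1-\beta}\le C+C\sum_{i\ge1}p_iP_i^{-1-\beta}\le C+C\int_K^\infty x^{-1-\beta}\,dx\le C.$$
Thus $Y'\le-c'KY+C$ while $Y\le2$. For large $K$ this keeps $Y\le1$ on $[0,t_1]$, and (4.2) finishes the proof. ∎

## 5. Sadovskii patches

Let $\|f\|_*=\int_Hx_2|f|$ and $E(f)=\frac12\int f\psi[f]$. Let $E_*$ be the supremum of $E$ over $\{0\le f\le1,\ \|f\|_*=1\}$, and let $\mathcal S$ be the set of maximizers. We use the following results of Choi, Jeong and Sim [CJS, Theorems 1.2 and 1.4] and of Abe, Choi, Jeong, Sim and Woo [ACJSW, Theorems 1.2 and 5.2, case $p=\infty$].

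**(S1)** $\mathcal S$ is nonempty. Every maximizing sequence has a subsequence that converges in $\|\cdot\|_*$, after horizontal translations, to an element of $\mathcal S$.

**(S2)** There are $W,C>0$ such that every element of $\mathcal S$ is a horizontal translate of some $1_A$ with
$$A=\{x\in H:\psi[1_A]>Wx_2\}=\{x\in H:|x_1|<l(x_2)\}\subset B_C,\qquad\partial_2\psi[1_A](0)>2W.$$
In our sign convention, $1_A(x+Wte_1)$ solves the Euler equation on $H$.

We do not need uniqueness of the maximizer. Dilation gives $E(f)\le E_*\|f\|_*^{4/3}$ for $0\le f\le1$. So (S1) also applies when $\limsup\|f_n\|_*\le1$ and $\liminf E(f_n)\ge E_*$.

On bounded subsets of $L^1\cap L^\infty$, smallness of $\|f\|_*$ implies smallness of $\|u[f]\|_\infty$. Indeed, by (2.1), the part of $f$ above height $\tau$ contributes $O((\|f\|_*/\tau)^{1/2})$, and the part below contributes $O(\sqrt{\tau R}+1/R)$ for any $R>0$.

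Consider a maximizer $1_A$ with axis $x_1=c_A$, and write $\psi=\psi[1_A]$. Its slice at height $s$ is an interval $(\lambda(s),2c_A-\lambda(s))$ with $\lambda(s)\le c_A$. If $G$ is the Green's function of $H$, then for $x_1<c_A$,
$$\partial_1\psi(x)=\int\big[G(x,(\lambda,s))-G(x,(2c_A-\lambda,s))\big]\,ds>0\qquad(x_2>0),$$
$$\frac d{dx_1}\partial_2\psi(x_1,0)=\frac1\pi\int\Big[\frac s{(x_1-\lambda)^2+s^2}-\frac s{(x_1-2c_A+\lambda)^2+s^2}\Big]ds>0.\tag{5.1}$$
Both integrands are nonnegative. Hence there is exactly one wall point to the left of the axis where $\partial_2\psi=W$. We call it the *nose*.

Let $\mathcal A$ be the family of maximizing sets with nose at the origin. By (S1) and (S2), it is compact in $\|\cdot\|_*$, and $\inf_{\mathcal A}c_A>0$. For $A\in\mathcal A$, let $S_A$ be the strain of $1_A$ at the origin, and let
$$V_A=u[1_A]+We_1=u[1_A]-u[1_A](0).$$
Then $V_{A,2}>0$ on $\{y_1\le0<y_2\}$. On the wall, $V_{A,1}$ is positive on $(-\infty,0)$ and negative on $(0,2c_A)$. The set $A^+=A\cup((0,2c_A)\times\{0\})=\{\psi/y_2>W\}$ is open in $\overline H$ and invariant under the flow of $V_A$.

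We need the following property of the corner. Finer information on its geometry can be found in [HT, GR].

**Lemma 5.1.** *As $r\to0$, $S_A(r)\to\infty$ uniformly in $A\in\mathcal A$. For each $A\in\mathcal A$, $|\lambda(s)|\le C_As/\ln(1/s)$ for small $s$.*

*Proof.* By (2.5),
$$\psi(y)/y_2-W=-V_{A,1}(y_1,0)+O(y_2).\tag{5.2}$$
By Fatou's lemma, (5.1) has a positive lower bound near $0$. So for a large constant $C_A$ and small $s$, the left side of (5.2) is positive at $(C_As,s)$ and negative at $(-C_As,s)$. This gives $|\lambda(s)|\le C_As$.

Up to an absolutely bounded error, $S_A(r)$ equals
$$\frac2\pi\int_A\frac{z_1z_2\,dz}{(|z|^2+r^2)^2}=\frac1\pi\int\Big[\frac s{\lambda^2+s^2+r^2}-\frac s{(2c_A-\lambda)^2+s^2+r^2}\Big]ds.$$
For small $r$ this is at least a positive multiple of $\ln(1/r)$, depending on $A$. It is continuous in $A$ and increases as $r$ decreases. By Dini's theorem, it diverges uniformly on $\mathcal A$.

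Finally, insert $-V_{A,1}(y_1,0)=(S_A(|y_1|)+O(1))y_1$ into (5.2) at $y=(\pm C_As/\ln(1/s),s)$, with a larger $C_A$. The logarithmic lower bound gives the second claim. ∎

Fix $r_\circ\le1$ such that $S_A(r)\ge2K$ for all $r\le r_\circ$ and $A\in\mathcal A$. We now construct an upstream region that vorticity cannot enter.

**Lemma 5.2.** *There are $d,\nu,\sigma\in(0,1)$ such that the region*
$$U=\{y\in\overline H:\ y_2+2y_1<0,\ \ y_2+\nu y_1<d\}$$
*has the following properties.*

*(i) $V_{A,1}>0$ on $\overline U\setminus\{0\}$ for all $A\in\mathcal A$.*

*(ii) Let $V$ be a continuous field with unique trajectories that satisfies (2.4) on $B_{r_\circ}$. Suppose that at each time $S\ge K/4$ on $(0,r_\circ]$, and $|V-V_A|\le\sigma$ on $\overline U$ for some $A\in\mathcal A$, which may depend on the time. Then no trajectory of $V$ enters $U$.*

*Proof.* Choose $R_1\ge1$ such that $V_{A,1}\ge W/2$ for $|y|\ge R_1$ and all $A$. We take $d\le r_\circ/4$ and $\nu\le d/R_1$. Then the steep side of $U$ lies in $B_{r_\circ}$, and $y_2\le2d$ on $\overline U\cap\{|y_1|\le R_1\}$.

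For $y\in\overline U$ with $|y_1|\le r_\circ$, (2.4) and (2.5) give $V_{A,1}\ge(2K-3C_0)|y_1|$. For $r_\circ\le|y_1|\le R_1$, compactness and (2.5) give $V_{A,1}\ge c-2C_0d$. So (i) holds for small $d$.

On $[-R_1,0]\times[d,2d]$, $V_{A,2}$ has a positive lower bound, uniformly in $A$. Further to the left, $V_{A,2}+\nu V_{A,1}\ge\nu W/2$. Choosing $\nu$ small and then $\sigma$ small, we get $V_{A,2}+\nu V_{A,1}\ge3\sigma$ on the long side of $U$. Hence $(y_2+\nu y_1)'>0$ there.

On the steep side, $(y_2+2y_1)'\ge(2S-3C_0)y_2>0$ away from the origin. The origin is itself a trajectory. This proves (ii). ∎

## 6. Proofs of Theorems 1 and 2

After a translation we may assume that $A\in\mathcal A$.

**Proposition 6.1.** *Fix $g,A,R_*$ as in Theorem 2, and $\Gamma>1$. For every sufficiently small $R_0$, with $\delta_0=R_0/\Gamma$, there are $\varepsilon,T,L_0>0$, $X_0\in\mathbb R$ and a compact $Q\subset A^+$ with the following property.*

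*Let $L\ge L_0$, and let $\omega_0\in\mathcal P_{R_*}$ satisfy $\omega_0\le1$ and $\|\omega_0-1_A\|_1<\varepsilon$. Extend the solution on $D_L$ by zero to $H$, and define $(w,V)$ by (2.2), using the wall particle with $X(T)=X_0$. Then:*

*(i) $(w,V)$ is a wall frame for $t\ge T$, and $S(t,r)\ge0$ for $t\ge T$ and $r\le R_0$.*

*(ii) $w(T)=0$ on $Z_-(\delta_0,R_0)$, and every particle in $Z_+(\delta_0,R_0)$ at time $T$ started in $Q$.*

*Proof. Step 1: parameters.* By Lemma 5.1, we may choose $r_\circ$ above so that also $\int_0^{r_\circ}\lambda(s)^2s^{-3}\,ds\le1$ for the given $A$. Then
$$\int_{B_{r_\circ}}k_-1_{A+\rho e_1}\le\tfrac12\qquad\text{for all }\rho\ge0.\tag{6.1}$$
By Lemma 5.1, (2.4) and (2.5), every sufficiently small $R_0<d$ satisfies
$$Z_+(\delta_0/2,R_0)\subset A^+,\qquad V_{A,1}>0\ \text{ on }[-R_0,-\delta_0]\times[0,R_0].$$

Choose $0<\rho\le\delta_0/2$ with $2\rho<\inf_{A'\in\mathcal A}c_{A'}$. Take it so small that translating any $A'\in\mathcal A$ by at most $2\rho$ changes $u[1_{A'}]$ by at most $\min(\sigma,W)/4$, and changes the strain at radius $r_\circ$ by at most $K/2$.

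Let $\Phi_t$ be the flow of $V_A$, and consider the closed set
$$F=\{y\in\overline U:y_1\le-\rho\}\cup\{y_1\le-\delta_0,\ 0\le y_2\le R_0\}.$$
On $F$, $V_{A,1}$ has a positive lower bound and $V_{A,2}\ge0$. Together with Lemma 5.2(ii), this shows that $F$ is backward invariant and that backward trajectories in $F$ move left at a uniform speed. Choose $T$ such that
$$\Phi_T(\overline{B_{R_*}})\cap F=\emptyset.\tag{6.2}$$
Let $Q\subset A^+$ be a compact neighbourhood, in $\overline H$, of $\Phi_{-T}(Z_+(\delta_0/2,R_0))$. Put $X_0=-WT-\rho$.

It suffices to prove (i) and (ii) for large $n$ along any sequence of such solutions $\omega_n$ with $L_n\to\infty$ and $\omega_n(0)\to1_A$ in $L^1$.

*Step 2: orbital stability.* Let $\psi_n$ be the stream function on $D_{L_n}$. The outer normal $\mathbf n$ has $\mathbf n_1\ge0$. Integrating by parts, and using $\nabla\psi_n\in L^2$ at infinity, we get
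$$\frac d{dt}\|\omega_n\|_*=\int\omega_n\,\partial_1\psi_n=-\frac12\int_{\partial D_{L_n}}|\nabla\psi_n|^2\,\mathbf n_1\le0.$$
Also
$$G(x,z)\le\frac1{2\pi}\ln\Big(1+\frac{2z_2}{|x-z|}\Big)\le z_2+\ln_+\frac1{|x-z|}.$$
By the maximum principle, $0\le\psi_n\le\psi[\omega_n]\le C$. The difference $h_n=\psi[\omega_n]-\psi_n$ extends oddly to a bounded harmonic function on $\{x_1<L_n\}$. Thus
$$|\nabla^kh_n(t,x)|\le C(L_n-x_1)^{-k}\qquad(k=1,2,3).\tag{6.3}$$

In particular, the conserved energy $\frac12\int\omega_n\psi_n$ tends to $E_*$. It is at most $E(\omega_n(t))$, while $\|\omega_n(t)\|_*\le1+o(1)$. By (S1),
$$\sup_{t\ge0}\ \inf_{f\in\mathcal S}\|\omega_n(t)-f\|_*\to0.\tag{6.4}$$

*Step 3: limits are travelling waves.* Suppose that $t_n\ge0$, $L_n-a_n\to\infty$, and $\omega_n(t_n,\cdot+a_ne_1)\to f\in\mathcal S$ in $\|\cdot\|_*$. We claim that
$$\omega_n(t_n+t,\cdot+a_ne_1)\to f(\cdot+Wte_1)\quad\text{in }\|\cdot\|_*,$$
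uniformly for bounded $t\ge0$, and that the flow maps and their inverses converge locally uniformly.

The shifted vorticities are bounded in $L^1\cap L^\infty$ and weak-* equicontinuous in time. Take a subsequential weak-* limit. By (6.3), the velocities converge locally uniformly to its half-plane velocity. The limit is therefore a Yudovich solution on $H$, and by uniqueness it is the travelling wave. Its velocity is log-Lipschitz, so the flows converge.

For the norm convergence, note that if $0\le f_n\le1$ and $1_{A'}\in\mathcal S$, then
$$\|f_n-1_{A'}\|_*=\|f_n\|_*+1-2\int_{A'}x_2f_n.$$
This tends to zero under weak-* convergence when $\|f_n\|_*\le1+o(1)$. The claim follows.

Apply it first with $t_n=a_n=0$. The choice of $Q$ and (6.2) give (ii). They also show that, for large $n$, $w_n(T)$ vanishes on $\overline U$ and on a fixed neighbourhood of the origin. Since $w_n(T)\to1_{A+\rho e_1}$, (6.1) gives
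$$\int_{B_{r_\circ}}k_-w_n(T)\le1.\tag{6.5}$$

*Step 4: the particle stays near the nose.* By (6.4), we can choose $A_n(t)\in\mathcal A$ and $\xi_n(t)\in\mathbb R$ such that
$$\|w_n(t)-1_{A_n(t)+\xi_n(t)e_1}\|_*\to0\quad\text{uniformly in }t.$$
If $w_n(t_n)\to1_{A'+\xi e_1}$ with $A'\in\mathcal A$, then $\xi_n(t_n)\to\xi$, by compactness of $\mathcal A$ and uniqueness of the nose.

We claim that for large $n$, $|\xi_n(t)|\le2\rho$ for all $t\ge T$. While this holds, (6.3) and the choice of $\rho$ give $X_n'\le-W/2$. So the particle remains on the flat wall, and $X_n\le0$.

By Step 3, the claim holds on $[T,T+2]$. If it fails for infinitely many $n$, choose $t_n\ge T$ and $\tau_n\in[1,2]$ such that it holds on $[T,t_n]$ and fails at $t_n+\tau_n$. Along a subsequence, $\tau_n\to\tau$ and $w_n(t_n)\to1_{A'+\xi e_1}$ with $|\xi|\le2\rho$.

By Step 3, $w_n(t_n+\tau_n)\to1_{A'+\xi'e_1}$, where $-\xi'$ is the position at time $\tau$ of the wall trajectory of $V_{A'}$ starting at $-\xi$. Unless $\xi=0$, this trajectory moves strictly towards $0$. So $|\xi'|<2\rho$, a contradiction.

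*Step 5: all smaller scales.* At wall points the Hessian of the odd harmonic function $h_n$ is off-diagonal. Hence (6.3) shows that $(w_n,V_n)$ is a wall frame for $t\ge T$, with $s\to0$ uniformly. By Step 4 and the choice of $\rho$, for large $n$ and all $t\ge T$,
$$S(t,r_\circ)\ge K,\qquad|V_n(t)-V_{A_n(t)}|\le\sigma\ \text{ on }\overline U.$$

The function $\inf_{r\le r_\circ}S(t,r)$ is continuous in $t$, because $w_n$ vanishes near the origin on bounded time intervals. At time $T$ it is at least $K/2$, by (6.5) and Proposition 4.2. While it is at least $K/4$, Lemma 5.2 gives $w_n=0$ on $U$, and Proposition 4.2 then improves the bound to $K/2$. So it is at least $K/2$ for all $t\ge T$. This proves (i). ∎

**Proof of Theorem 2.** Apply Proposition 6.1 with $\ln\Gamma=M(\mu/\pi)+1$ and $R_0\le\mu/2$. Then apply Proposition 3.1 from time $T$, with $a=0$ and $b=\mu$. ∎

**Proof of Theorem 1.** By spatial scaling we may take $R=R_*$. Apply Proposition 6.1 with $g\equiv0$ and $\Gamma=e^{2N+2}$. Choose a smooth $\omega_*\in\mathcal P_R$ with $\omega_*\le1$, $\omega_*=1$ near $Q$, and $\|\omega_*-1_A\|_1<\varepsilon/2$. Let $x_*e_1$ be the wall point that the flow of $\omega_*$ carries to $(X_0+e^{N+1}\delta_0)e_1$ at time $T$. It lies in $Q$.

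Suppose that $\omega_0\in\mathcal P_R$ satisfies the following two conditions:

1. $\|\omega_0-\omega_*\|_{W^{1,\infty}}<\varepsilon'$.
2. $\omega_0$ attains its maximum at a wall point within distance $\varepsilon'$ of $x_*e_1$.

We show that the conclusion of the theorem holds if $\varepsilon'$ is small. Dividing $\omega_0$ by its maximum only rescales time and changes $\omega_0$ by $O(\varepsilon')$. So we may assume that $\max\omega_0=\operatorname{osc}\omega_0=1$. Proposition 6.1 applies to $\omega_0$.

By (2.6) and Theorem 3(a), the time-$T$ flow maps and their inverses are uniformly Lipschitz. They converge to those of $\omega_*$ as $\varepsilon'\to0$. Near $Q$, both $1-\omega_0$ and $|\nabla\omega_0|$ are $O(\varepsilon')$. Hence, for small $\varepsilon'$,
$$w(T)\ge1-\eta,\qquad|\nabla w(T)|\le1/R_0\qquad\text{on the convex set }Z_+(\delta_0,R_0).$$
Moreover $w(T,r_*e_1)=1$ for some $r_*\in[e^N\delta_0,e^{-N}R_0]$. Proposition 3.2 bounds the lower limit from below by $1/\pi$, and Theorem 3(a) bounds the upper limit by $1/\pi$.

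It remains to find an open set on which conditions 1 and 2 hold. For small $a>0$, the smooth function
$$\omega_a(x)=\omega_*(x)\big(1-ax_2-a(x_1-x_*)^2\big)$$
belongs to $\mathcal P_R$ and lies within $\varepsilon'/2$ of $\omega_*$. It attains its maximum only at $x_*e_1$, and $\partial_2\omega_a=-a$ near that point. Any function sufficiently close to $\omega_a$ in $W^{1,\infty}$ therefore attains its maximum near $x_*e_1$ and is strictly decreasing in $x_2$ there, so its maximum lies on the wall. Thus conditions 1 and 2 hold on a neighbourhood of $\omega_a$ in $\mathcal P_R$. ∎
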